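\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ind}[1]{\mathbf 1[#1]}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Power maps and the failure of strong conciseness]{Power maps of $p$-groups and the failure of strong conciseness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Detomi, Morigi and Shumyatsky conjectured that a word with only countably many values in a profinite group has finite verbal subgroup. We disprove this, and with it the Strong Conciseness Conjecture. The conjecture fails for $x^4$, for the $n$th power of every non-trivial word when $n$ is not squarefree, and for the $n$-Engel word exactly when $n\ge3$. The result on powers comes from a theorem saying that the $p^2$th power map of a pro-$p$ group can be prescribed almost arbitrarily. The same constructions disprove the L\'evai--Pyber conjecture and give a negative answer to the probability gap question for laws in finite groups. Our first counterexample is centre-by-metabelian, and we prove that there is no metabelian one for any word.
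\end{abstract}

\maketitle

\section{Introduction}

Let $w$ be a group word and $G$ a profinite group. Write $G_w$ for the set of values of $w$ in $G$, and $w(G)$ for the closed subgroup they generate. Detomi, Morigi and Shumyatsky \cite{DMS} conjectured that
\begin{center}
\emph{if $G_w$ is countable, then $w(G)$ is finite.}
\end{center}
Following Detomi, Klopsch and Shumyatsky \cite{DKS}, call $w$ \emph{strongly concise} in a class of profinite groups if, in that class, $|G_w|<2^{\aleph_0}$ implies that $w(G)$ is finite. Their Strong Conciseness Conjecture says that every word is strongly concise in the class of all profinite groups. They also made two weaker conjectures \cite[Conjectures 1.5 and 1.6]{DKS}: if $|G_w|<2^{\aleph_0}$, then $w(G)$ is generated by finitely many $w$-values, and $w$ is a law in some open subgroup of $G$.

The previous results that we know of all support these conjectures.
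\begin{itemize}
\item Multilinear commutator words and the words $x^2$, $x^3$, $x^6$, $[x,y,y]$ are strongly concise. So is every word that defines a nilpotent variety \cite{DMS,DKS}.
\item Every word is strongly concise in profinite groups that are nilpotent \cite{DKS}, virtually nilpotent \cite{Det} or linear \cite{HZ}.
\item The Engel words $[x,{}_ny]=[x,y,\dots,y]$ are strongly concise in finitely generated profinite groups. This is due to Khukhro and Shumyatsky \cite{KS}, who left the general case open.
\item If $|G_w|<2^{\aleph_0}$, then $w(w(G))$ is finite \cite{Sh}.
\end{itemize}
We show that all four conjectures are false.

\begin{main}\label{A}
There is a centre-by-metabelian pro-$2$ group of exponent $8$ whose set of fourth powers is countably infinite.
\end{main}

This is an instance of a general fact about power maps.

\begin{main}\label{B}
Let $p$ be a prime and $q\ge p^2$ a power of $p$. Let $B$ be a pro-$p$ group and $V$ a closed normal elementary abelian subgroup, written additively. Let $I$ be a set and $f\colon V\to\F_p^I$ any continuous map such that
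\[
f(\lambda a)=\lambda f(a),\qquad f(a^b)=f(a)\qquad(\lambda\in\F_p,\ a\in V,\ b\in B).
\]
Then there are a pro-$p$ group $G$, a continuous epimorphism $\pi\colon G\to B$, and a closed central subgroup of $G$, contained in $\ker\pi$ and identified with $\F_p^I$, such that
\[
g^q=f(\pi(g))\qquad\text{for all }g\in\pi^{-1}(V).
\]
If $B$ is soluble, so is $G$. If $B$ and $I$ are finite, so is $G$.
\end{main}

Both conditions on $f$ are clearly necessary. The point is that $q$ is fixed, while the dimension of $V$ and the function $f$ are unrestricted.

The conjectures fail for large families of words. Recall that a \emph{commutator word} is an element of the derived subgroup of a free group.

\begin{main}\label{C}
Suppose that either
\begin{enumerate}
\item[(a)] $w=v^n$, where $v$ is any non-trivial word and the positive integer $n$ is divisible by the square of a prime $p$; or
\item[(b)] $w=[x,{}_ny]$ with $n\ge3$, and $p=2$.
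\end{enumerate}
Then there is a soluble pro-$p$ group $G$ such that $G_w$ is countably infinite and $w(G)$ is an infinite central elementary abelian subgroup. In particular, $w(G)$ is not finitely generated.

In case \textup{(a)}, $G$ can be chosen so that $w$ is not a law in any open subgroup. If $v$ is a commutator word, $G$ can instead be chosen finitely generated.
\end{main}

For example, $[x,y]^4$ has exactly $\aleph_0$ values in a certain $2$-generator pro-$2$ group. Together with \cite{DKS}, part (b) shows that \emph{the $n$-Engel word is strongly concise if and only if $n\le2$}.

These examples also settle two problems in probabilistic group theory. A word $w$ has a \emph{probability gap} if there is $\delta>0$ such that $w$ is a law in every finite group in which it takes the value $1$ with probability greater than $1-\delta$. Gaps are known for $x^2$, $x^3$, $[x,y]$, the $2$-Engel word and the metabelian word; see \cite{Dix,DJMN,ABGK}. It was open whether every word has a gap, even for power words \cite[Questions 1.1 and 13.1]{ABGK}.

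L\'evai and Pyber \cite{LP} conjectured that if the solutions of $x^n=1$ in a profinite group form a set of positive Haar measure, then this set contains a coset of an open subgroup. This is Problem 14.53 of the Kourovka Notebook. It is true for $n=2$ \cite{LP} and for $n=3$ \cite{AM}.

\begin{main}\label{D}
Let $w$ and $p$ be as in Theorem \ref{C}, and let $0<\delta<1$.
\begin{enumerate}
\item[(i)] There is a finite $p$-group in which $w$ is not a law, but takes the value $1$ with probability greater than $1-\delta$.
\item[(ii)] There is a soluble pro-$p$ group in which the solution set of $w=1$ has Haar measure greater than $1-\delta$ and empty interior.
\end{enumerate}
In particular, the L\'evai--Pyber conjecture is false for every $n$ that is not squarefree.
\end{main}

Finally, we show that the examples are sharp in two respects.

\begin{main}\label{E}
\textup{(i)} Every word is strongly concise in the class of metabelian profinite groups.

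\textup{(ii)} The word $x^n$ is strongly concise in the class of soluble profinite groups if and only if $n$ is squarefree.
\end{main}

We do not decide whether $x^p$ is strongly concise in all profinite groups for primes $p\ge5$. The remaining power words reduce to this case (Remark \ref{primes}). Nor do we decide the older question, recalled in \cite{DMS}, of whether a word with \emph{finitely} many values in a profinite group has finite verbal subgroup.

The constructions are elementary. The Clifford groups in Section 2 are classical. The idea of making a central word value detect a relation in the top group of a wreath-like extension is in the spirit of the work of Vaughan-Lee \cite{VL} and Kleiman \cite{Kl} on varieties of groups.

\subsection*{Notation}
We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. The symbol $\ind{P}$ is $1$ if the statement $P$ holds and $0$ otherwise. Finite generation of profinite groups is meant topologically.

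\section{The fourth power}

\subsection{Gluing}\label{glue}
We shall use the following fibre product several times. Let $B$ be a pro-$p$ group with finite continuous quotients $B_i$, $i\in I$. For each $i$ let $\pi_i\colon X_i\to B_i$ be an epimorphism of finite $p$-groups, and let $z_i\in\ker\pi_i$ be a central element of $X_i$ of order $p$. Put
\[
G=\Bigl\{(b,(x_i))\in B\times\prod_{i\in I}X_i:\ \pi_i(x_i)\text{ is the image of $b$ in $B_i$ for all }i\Bigr\}.
\]
This is a pro-$p$ group, and the projection $\pi\colon G\to B$ is onto. Its kernel contains the central subgroup $\prod_i\langle z_i\rangle$, which we identify with $\F_p^I$. Words are evaluated in $G$ coordinatewise. We say that $G$ is obtained by \emph{gluing the $X_i$ over $B$}.

\subsection{Clifford groups}
Let $\Omega$ be a finite set. Consider the real Clifford algebra with generators $e_\omega$, $\omega\in\Omega$, and relations $e_\omega^2=1$ and $e_\omega e_{\omega'}=-e_{\omega'}e_\omega$ for $\omega\ne\omega'$. The elements $\pm e_{\omega_1}\cdots e_{\omega_r}$ with distinct $\omega_i$ form a group $E(\Omega)$ of order $2^{|\Omega|+1}$. The set $\{\omega_1,\dots,\omega_r\}$ is the \emph{support} of such an element.

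Put $z=-1$, and identify subsets of $\Omega$ with vectors in $\F_2^\Omega$. Taking supports gives an isomorphism $E(\Omega)/\langle z\rangle\cong\F_2^\Omega$. If $a,b$ have supports $\alpha,\beta$, then
\begin{equation}\label{cliff}
a^2=z^{|\alpha|(|\alpha|-1)/2},\qquad [a,b]=z^{|\alpha||\beta|-|\alpha\cap\beta|}.
\end{equation}
Permutations of $\Omega$ act on $E(\Omega)$ as automorphisms fixing $z$.

Let $V$ be a finite elementary abelian $2$-group, written multiplicatively and acting on itself by translation. Put $X(V)=V\ltimes E(V)$. For $x=sa$, where $s\in V$ and $a\in E(V)$ has support $\alpha$, let $\eps(x)=|\alpha|\bmod2$. Then $x\mapsto(\eps(x),s)$ is an epimorphism $X(V)\to\F_2\times V$, and the central element $z$ lies in its kernel.

\begin{lem}\label{four}
For $x=sa\in X(V)$ we have $x^4=z^{\eps(x)\ind{s\ne1}}$.
\end{lem}

\begin{proof}
The support of $x^2=a^sa$ is the symmetric difference of $\alpha s$ and $\alpha$. If $s=1$ it is empty, so $x^4=1$. If $s\ne1$, it is the union of those pairs $\{\omega,\omega s\}$ that meet $\alpha$ in exactly one point. The number $r$ of such pairs has the same parity as $|\alpha|$. By \eqref{cliff}, $x^4=z^{r(2r-1)}=z^{|\alpha|}$.
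\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $V_\infty=C_2^{\N}$. For $d\ge1$ let $V_d=C_2^d$ be its quotient given by the first $d$ coordinates, and write $s_d$ for the image of $s\in V_\infty$. Let $G$ be obtained by gluing the groups $X(V_d)$ over $\F_2\times V_\infty$. If $\pi(g)=(\eps,s)$, then Lemma \ref{four} gives
\[
g^4=\bigl(\eps\cdot\ind{s_d\ne1}\bigr)_{d\ge1}\in\F_2^{\N}.
\]
So the fourth powers in $G$ are exactly the zero sequence and the sequences $(0,\dots,0,1,1,1,\dots)$. They form a countably infinite set, and $G$ has exponent $8$. Each $X(V_d)/\langle z\rangle\cong C_2\wr V_d$ is metabelian, so $G$ is centre-by-metabelian.
\end{proof}

\section{Prescribing the power map}

Fix a prime $p$ and a power $q\ge p^2$ of $p$. Let $V$ be a finite $\F_p$-vector space. Call a function $f\colon V\to\F_p$ \emph{realisable} if there are a finite $p$-group $X$ of derived length at most $q$, an epimorphism $\pi\colon X\to V$, and a central element $z\in\ker\pi$ of order $p$ such that
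\[
x^q=z^{f(\pi(x))}\qquad\text{for all }x\in X.
\]

\begin{lem}\label{basic}
Let $W\ne0$ be a finite $\F_p$-vector space. The function $(\eps,s)\mapsto\eps\cdot\ind{s\ne0}$ on $\F_p\times W$ is realisable.
\end{lem}

\begin{proof}
Put $m=q/p$, which is a power of $p$ with $m\ge p$. Let $M=\F_p^W$, with $W$ permuting the coordinates by translation. Take the tensor algebra of $M$ modulo the terms of degree greater than $m$, and let $U$ be its group of elements with constant term $1$. This is a finite $p$-group of class at most $m$, on which $W$ acts. Taking the linear term is a $W$-equivariant epimorphism $U\to M$. If $a\in U$ has linear term $\gamma$, then
\begin{equation}\label{tensor}
a^m=1+(a-1)^m=1+\gamma^{\otimes m}.
\end{equation}

Let $\sigma_p(\gamma)$ be the $p$th elementary symmetric function of the coordinates $\gamma_\omega$ of $\gamma$. Let $S\le M^{\otimes m}$ be the span of all tensors $\gamma^{\otimes m}$. The polynomial $\sigma_p^{m/p}$ is homogeneous of degree $m$, and each monomial of degree $m$ in the $\gamma_\omega$ is a coordinate of $\gamma^{\otimes m}$. Hence there is a linear map $\ell\colon S\to\F_p$ with
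\[
\ell(\gamma^{\otimes m})=\sigma_p(\gamma)^{m/p}=\sigma_p(\gamma)\qquad(\gamma\in M).
\]
It is $W$-invariant because $\sigma_p$ is symmetric, and non-zero because $|W|\ge p$.

The subgroup $1+S\cong S$ is central in $U$. So we may form
\[
X=(W\ltimes U)/(1+\ker\ell).
\]
Let $z$ be the image of $1+\xi$, where $\ell(\xi)=1$. It is central in $X$ and has order $p$. The derived length of $X$ is at most $m+1\le q$.

Let $x=sa$, where $s\in W$ and $a\in U$ has linear term $\alpha$. Put $\eps(x)=\sum_\omega\alpha_\omega$. The map $x\mapsto(\eps(x),s)$ induces an epimorphism $X\to\F_p\times W$ with $z$ in its kernel. The element $x^p$ lies in $U$, and its linear term $\gamma$ is given by $\gamma_\omega=\sum_{i=0}^{p-1}\alpha_{\omega+is}$. By \eqref{tensor}, $x^q=(x^p)^m=z^{\sigma_p(\gamma)}$ in $X$.

If $s=0$, then $\gamma=0$ and $x^q=1$. If $s\ne0$, then $\gamma$ is constant on each coset $C$ of $\langle s\rangle$, with value $\alpha_C=\sum_{\omega\in C}\alpha_\omega$. In $\F_p[T]$ we then have
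\[
\prod_{\omega\in W}(1+\gamma_\omega T)=\prod_C(1+\alpha_CT)^p=\prod_C(1+\alpha_CT^p).
\]
Comparing coefficients of $T^p$ gives $\sigma_p(\gamma)=\sum_C\alpha_C=\eps(x)$.
\end{proof}

\begin{lem}\label{all}
Every function $f\colon V\to\F_p$ with $f(\lambda a)=\lambda f(a)$ for all $\lambda\in\F_p$ and $a\in V$ is realisable.
\end{lem}

\begin{proof}
The zero function is realised by $V\times C_p$. The identity function on $\F_p$ is realised by the cyclic group of order $pq$. If $(X',z)$ realises $f'\colon V'\to\F_p$ and $\varphi\colon V\to V'$ is linear, then the fibre product $V\times_{V'}X'$ realises $f'\circ\varphi$. If $(X_1,z_1)$ and $(X_2,z_2)$ realise $f_1$ and $f_2$ on $V$, then
\[
(X_1\times_VX_2)/\langle(z_1,z_2^{-1})\rangle
\]
realises $f_1+f_2$.

For each one-dimensional subspace $L$ of $V$, choose a linear map $\eps_L\colon V\to\F_p$ that agrees with $f$ on $L$. Then
\[
f(a)=\sum_L\bigl(\eps_L(a)-\eps_L(a)\ind{a\notin L}\bigr)\qquad(a\in V).
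\]
Each $\eps_L$ is realisable. The function $-\eps_L(a)\ind{a\notin L}$ is zero if $L=V$. Otherwise it is the pullback of the function in Lemma \ref{basic} along the linear map $a\mapsto(-\eps_L(a),a+L)$ from $V$ to $\F_p\times V/L$. So $f$ is a sum of realisable functions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose first that $B$ is finite and $|I|=1$. If $f=0$, take $G=B\times C_p$. Otherwise let $(X,z)$ realise $f$, by Lemma \ref{all}. Choose an epimorphism $F\to B$, $g\mapsto\bar g$, with $F$ free, and let $H$ be the preimage of $V$. Since $H$ is free, the map $H\to V$ lifts to a homomorphism $\theta\colon H\to X$. Let $t_1,\dots,t_r$ be a transversal for the normal subgroup $H$ in $F$, and define
\[
\Theta\colon H\to X^r,\qquad h\mapsto\bigl(\theta(h^{t_1}),\dots,\theta(h^{t_r})\bigr).
\]
The kernel $N$ of $\Theta$ is the intersection of the $F$-conjugates of $\ker\theta$. Thus $G=F/N$ is a finite $p$-group mapping onto $B$. Since $H/N$ embeds in $X^r$, the derived length of $G$ exceeds that of $B$ by at most $q$.

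As $f$ is invariant under $B$, we have
\[
\Theta(h^q)=(z,\dots,z)^{f(\bar h)}\qquad(h\in H).
\]
Choose $h_0\in H$ with $f(\bar h_0)=1$, and put $\zeta=h_0^qN$. Then $\zeta$ has order $p$, it maps to $1$ in $B$, and $h^qN=\zeta^{f(\bar h)}$ for all $h\in H$. For $g\in F$ we get $\zeta^g=(h_0^g)^qN=\zeta$, so $\zeta$ is central. This proves the special case.

In general, let $f_i$ be the $i$th coordinate of $f$. By continuity and compactness, there is an open normal subgroup $N_i$ of $B$ such that $f_i$ is constant on the cosets of $V\cap N_i$. Apply the special case to $B/N_i$, its subgroup $VN_i/N_i$, and the function induced by $f_i$. Gluing the resulting groups over $B$ gives the required group $G$. It is finite if $B$ and $I$ are finite. If $B$ is soluble, the groups being glued have bounded derived length, so $G$ is soluble.
\end{proof}

\section{Powers of words}

We prove the assertions of Theorem \ref{C} in case (a). Write $n=qr$, where $q\ge p^2$ is a power of $p$ and $p\nmid r$. Let $v$ have $k$ variables, and let $w=v^n$.

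Suppose we have a countably based soluble pro-$p$ group $B$ and a closed normal elementary abelian subgroup $V$ such that
\begin{equation}\label{hyp}
\begin{gathered}
B_v\subseteq V,\text{ and every open subgroup of $V$}\\
\text{contains a non-trivial $v$-value.}
\end{gathered}
\end{equation}
Then $V$ is infinite. Choose a chain $V=V_1>V_2>\cdots$ of closed normal subgroups of $B$ with $|V_i:V_{i+1}|=p$ and trivial intersection. Let $\lambda_i\colon V_i\to\F_p$ be a homomorphism with kernel $V_{i+1}$. Define $f=(f_i)\colon V\to\F_p^{\N}$ by
\[
f_i(a)=\lambda_i(a)\ \text{ if }a\in V_i,\qquad f_i(a)=0\ \text{ if }a\notin V_i.
\]
The pro-$p$ group $B$ acts trivially on each $V_i/V_{i+1}$, so $f$ satisfies the hypotheses of Theorem \ref{B}. If $a\in V_i\setminus V_{i+1}$, then $f(a)$ has exactly one non-zero coordinate, the $i$th. In particular $f(V)$ is countable.

Let $\pi\colon G\to B$ be given by Theorem \ref{B}. Then $G$ is soluble, and
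\begin{equation}\label{values}
w(g_1,\dots,g_k)=r\cdot f\bigl(v(\pi(g_1),\dots,\pi(g_k))\bigr)\in\F_p^{\N}.
\end{equation}
So $G_w$ is countable. By \eqref{hyp}, there are $v$-values in $V_i\setminus V_{i+1}$ for infinitely many $i$, so $G_w$ is infinite. Hence $w(G)$ is an infinite central elementary abelian subgroup. It remains to choose $B$.

\subsection*{An arbitrary word $v$}
Free groups are residually finite $p$-groups, so $v$ is not a law in some finite $p$-group $P$. Passing to a quotient, we may assume that $|v(P)|=p$. Take $B=P^{\N}$ and $V=v(P)^{\N}$. Every open subgroup of $B$ contains one of the factors $P$, and every open subgroup of $V$ contains one of the factors $v(P)$. Thus \eqref{hyp} holds, and $v$ is not a law in any open subgroup of $B$. Since $f$ vanishes only at $0$, formula \eqref{values} shows that $w$ is not a law in any open subgroup of $G$.

\subsection*{A commutator word $v$}
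Define
\[
B_0=\Z_p,\qquad B_{i+1}=B_i\ltimes\F_p[[B_i]],
\]
where $B_i$ acts on its completed group algebra by right multiplication. Each $B_i$ is an infinite soluble pro-$p$ group on $i+1$ generators. It maps onto the iterated regular wreath product $W_i$, where $W_0=C_p$ and $W_{i+1}=C_p\wr W_i$. By the Kaloujnine--Krasner theorem, every finite $p$-group embeds in some $W_i$. So $v$ is not a law in every $B_i$, although it is a law in $B_0$. Choose $i$ such that $v$ is a law in $Q=B_i$ but not in $B=B_{i+1}$. Put $V=\F_p[[Q]]$, so that $B_v\subseteq V$.

For $g=(g_1,\dots,g_k)\in Q^k$ and $a_1,\dots,a_k\in V$, collecting terms gives
\[
v(g_1a_1,\dots,g_ka_k)=\sum_ja_jD_j(g),
\]
with $D_j(g)\in\F_p[Q]$ independent of $a_1,\dots,a_k$. Some $D=D_j(g)$ is non-zero, and then the non-zero left ideal $VD$ consists of $v$-values.

This ideal is infinite. Otherwise $D$ would be fixed under left multiplication by an open subgroup of $Q$. That is impossible, since such a subgroup is infinite and $D$ has finite non-empty support. Hence $VD$ meets every open subgroup of $V$ non-trivially, and \eqref{hyp} holds.

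Finally, replace $G$ by a finitely generated closed subgroup that maps onto $B$. By \eqref{values}, this does not change the set of $w$-values. This completes case (a). For $v=[x,y]$ we can take $B=B_1$, so two generators suffice. \qed

\section{Engel words}

We prove Theorem \ref{C} in case (b). Given $n\ge3$, let $q\ge2$ be the power of $2$ with $q<n\le2q$. Write
\[
n=q+1+j,\qquad 0\le j\le q-1.
\]

Let $V$ be a finite elementary abelian $2$-group, and put $A=V\times\langle\sigma\rangle$, where $\sigma$ has order $q$. Let
\[
E=\prod_{C\in A/V}E(C)
\]
be the direct product of the Clifford groups on the $q$ cosets of $V$. It contains elements $e_\omega$ for all $\omega\in A$, and $A$ acts on it by $e_\omega^s=e_{\omega s}$, permuting the factors. Put $Y=A\ltimes E$.

Let $Z$ be the subgroup generated by the elements $z$ of the $q$ factors. Taking supports identifies $E/Z$ with the regular module $\F_2[A]$. Both $E$ and $V$ centralise $Z$, and $Z\cong\F_2[\langle\sigma\rangle]$ as a $\langle\sigma\rangle$-module. Put $Z_i=Z(\sigma-1)^i$. These subgroups are normal in $Y$, and $|Z_i:Z_{i+1}|=2$ for $0\le i<q$. Define
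\[
Y_n(V)=Y/Z_{j+1},
\]
and let $\zeta$ generate its central subgroup $Z_j/Z_{j+1}$. For $y=tb$, with $t\in A$ and $b\in E$, let $\eps(y)$ be the parity of the size of the support of $b$. Then $y\mapsto(\eps(y),t)$ induces an epimorphism $Y_n(V)\to\F_2\times A$ with $\zeta$ in its kernel.

\begin{lem}\label{engel}
Let $x=sa$ and $y=tb$, where $s,t\in A$ and $a,b\in E$. In $Y_n(V)$ we have
\[
[x,{}_ny]=\zeta^{\,\eps(y)\,\kappa(t)\,\ind{s\notin\langle t\rangle}},
\]
where $\kappa(t)=\ind{t\text{ has order }q}$ if $j=0$, and $\kappa(t)=\ind{\langle t\rangle V=A}$ if $j>0$.
\end{lem}

\begin{proof}
Let $\alpha,\beta\in\F_2[A]$ be the supports of $a,b$, and put $c_i=[x,{}_iy]\in Y$. The element $c_1=a^{-1}(b^{-1})^sa^tb$ has support $\alpha(1+t)+\beta(1+s)$. Each further commutation with $y$ multiplies the support by $1+t$. Since $(1+t)^q=0$, we have $c_{q+1}\in Z$, and $c_q$ has support
\[
\gamma=\beta(1+s)(1+t)^{q-1}=\beta(1+s)(1+t+\dots+t^{q-1}).
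\]
We first work in $Y/Z_1$, where $Z/Z_1=\langle z\rangle$ is central of order $2$. We claim that
\begin{equation}\label{claim}
c_{q+1}=z^{\,\eps(y)\,\ind{t\text{ has order }q}\,\ind{s\notin\langle t\rangle}}\quad\text{in }Y/Z_1.
\end{equation}

If $t$ has order less than $q$, then $\gamma=0$, so $c_q$ is central and \eqref{claim} holds. Suppose that $t$ has order $q$. For a coset $O$ of $\langle t\rangle$ in $A$, put $\beta_O=|\beta\cap O|\bmod2$. Then $\gamma$ is the union of the cosets $O$ with $\beta_O+\beta_{Os^{-1}}=1$. Summing over all $O$ shows that there is an even number of them. Up to a power of $z$, the element $c_q$ is the product over these cosets of the elements $e_O=\prod_{\omega\in O}e_\omega$. There are two cases.
\begin{itemize}
\item $\langle t\rangle V=A$. Each $O$ meets each coset of $V$ exactly once. So the factors of $e_O$ commute, and $e_O^t=e_O$.
\item $q=2$ and $t\in V$. Each $O$ consists of two points in one coset of $V$, and $e_O^t=ze_O$.
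\end{itemize}
In both cases $c_q^t=c_q$, and $|\gamma\cap C|$ is even for every coset $C$ of $V$. Applying \eqref{cliff} in each factor of $E$, we obtain
\[
c_{q+1}=[c_q,b]=z^{|\gamma\cap\beta|},\qquad
|\gamma\cap\beta|\equiv\sum_O(\beta_O+\beta_{Os^{-1}})\beta_O\pmod2.
\]
If $s\in\langle t\rangle$, the sum is zero. Suppose that $s\notin\langle t\rangle$. In both cases above $A/\langle t\rangle$ is elementary abelian, so $O\mapsto Os^{-1}$ is an involution without fixed points. The terms $\beta_{Os^{-1}}\beta_O$ therefore cancel in pairs, leaving $\sum_O\beta_O^2=\eps(y)$. This proves \eqref{claim}, which is the lemma for $j=0$.

Now let $j>0$ and $t\in\sigma^iV$. Then $y$ acts on $Z$ as $\sigma^i$, so in module notation $c_n=c_{q+1}(\sigma^i-1)^j$. The operator $(\sigma^i-1)^j$ induces a map $Z/Z_1\to Z_j/Z_{j+1}$. This map is an isomorphism if $i$ is odd and zero if $i$ is even. Moreover, $i$ is odd exactly when $\langle t\rangle V=A$, and then $t$ has order $q$. So the lemma follows from \eqref{claim}.
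\end{proof}

With $V_d$ and $V_\infty$ as in the proof of Theorem \ref{A}, glue the groups $Y_n(V_d)$ over the abelian group $\F_2\times V_\infty\times\langle\sigma\rangle$. The result is a pro-$2$ group $G$ of derived length at most $3$. Let $g,h\in G$ have images $(\eps',s)$ and $(\eps,t)$, where $s,t\in V_\infty\times\langle\sigma\rangle$. Write $s_d,t_d$ for the images of $s,t$ in $V_d\times\langle\sigma\rangle$. By Lemma \ref{engel},
\[
[g,{}_nh]=\bigl(\eps\,\kappa(t_d)\,\ind{s_d\notin\langle t_d\rangle}\bigr)_{d\ge1}\in\F_2^{\N}.
\]
If one term of this sequence is $1$, so are all later terms. Hence $[x,{}_ny]$ has only countably many values. Taking $\eps=1$, $t=\sigma$ and $s\in V_\infty$, we obtain every sequence $(0,\dots,0,1,1,\dots)$. So there are infinitely many values, all in the central subgroup $\F_2^{\N}$. This completes the proof of Theorem \ref{C}. \qed

\section{Word probabilities}

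\begin{proof}[Proof of Theorem \ref{D}]
Let $G$ be as in Theorem \ref{C}, and let $w$ have $k$ variables. The fibres of $w\colon G^k\to G$ form a countable partition of $G^k$ into closed sets. So finitely many of them have total Haar measure greater than $1-\delta$. The corresponding values generate a finite central subgroup $K$. Since $w(G)$ is infinite, $w$ is not a law in $G/K$, and hence not in some finite continuous quotient $P$ of $G/K$. In $P$ the word $w$ takes the value $1$ with probability greater than $1-\delta$. This proves (i).

For (ii) we use the usual product argument; compare \cite{AM}. For $i\ge1$ let $P_i$ be a quotient of $G$ as in (i), with $2^{-i}\delta$ in place of $\delta$. Let $S_i\subsetneq P_i^k$ be the solution set of $w=1$. The pro-$p$ group $\prod_iP_i$ is soluble, and the solution set of $w=1$ in it is $\prod_iS_i$. This set has measure at least $\prod_i(1-2^{-i}\delta)>1-\delta$. It has empty interior because every $S_i$ is a proper subset.
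\end{proof}

\begin{rem}
For power words the finite examples can be made explicit. Apply Lemma \ref{all} to a non-zero function on $\F_p^d$ supported on one line. For each power $q\ge p^2$ of $p$ and each $d\ge1$, this gives a finite group of exponent $pq$ in which the proportion of elements with $x^q\ne1$ is exactly $(p-1)/p^d$.
\end{rem}

\section{Positive results}

An infinite profinite group has at least $2^{\aleph_0}$ elements, and so does an infinite conjugacy class in a profinite group \cite[Lemma 2.2]{DKS}. Thus if $|G_w|<2^{\aleph_0}$, every $w$-value has finitely many conjugates.

\subsection{Metabelian groups}
The next lemma adapts the familiar fact that a polynomial of bounded degree is killed by iterated differences.

\begin{lem}\label{cube}
Let $w$ be a commutator word of length $L$ in $k$ variables, and put $m=2L$. Let $G$ be a metabelian group and $x,s_1,\dots,s_m\in G^k$. For $J\subseteq\{1,\dots,m\}$ let $s_J\in G^k$ be the product of the $s_j$, $j\in J$, in increasing order. Then $w(x)$ lies in the normal closure of the elements $w(xs_J)$ with $J\ne\varnothing$.
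\end{lem}

\begin{proof}
We may assume that $G$ is the free metabelian group on the entries of $x,s_1,\dots,s_m$. Put $T=G/G'$ and $R=\Z[T]$, and write $\bar g$ for the image of $g$ in $T$. The Magnus embedding provides a free $R$-module $M$ and a map $\partial\colon G\to M$ that is injective on $G'$ and satisfies
\[
\partial(gh)=\partial(g)+\bar g\,\partial(h).
\]
On $G'$ it is a homomorphism, and $\partial(gcg^{-1})=\bar g\,\partial(c)$ for $c\in G'$.

Expanding $w$ letter by letter gives
\[
\partial(w(y))=\sum_{l=1}^L\pm\chi_l(y)\,\partial(\rho_l(y))\qquad(y\in G^k),
\]
where each $\rho_l\colon G^k\to G$ is a coordinate projection and each $\chi_l\colon G^k\to T$ is a homomorphism. Put $\psi_l(y)=\chi_l(y)\overline{\rho_l(y)}$. Consider all functions $G^k\to M$ of the form
\[
\varphi(y)=\sum_lr_l\,\chi_l(y)\,\partial(\rho_l(y))+\sum_l\psi_l(y)\,\mu_l\qquad(r_l\in R,\ \mu_l\in M).
\]
For $s\in G^k$ and a homomorphism $\chi\colon G^k\to T$, put
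\[
(\Delta_{s,\chi}\varphi)(y)=\varphi(ys)-\chi(s)\varphi(y).
\]
This function has the same form, with $r_l$ and $\mu_l$ replaced by
\[
(\chi_l(s)-\chi(s))\,r_l\qquad\text{and}\qquad(\psi_l(s)-\chi(s))\,\mu_l+r_l\,\chi_l(s)\,\partial(\rho_l(s)).
\]
So $L$ such operators, with $\chi=\chi_1,\dots,\chi_L$, make every $r_l$ zero. Then $L$ more, with $\chi=\psi_1,\dots,\psi_L$, make every $\mu_l$ zero. This holds whatever shifts $s$ are used.

Apply this to $\varphi(y)=\partial(w(y))$, using the shifts $s_m,\dots,s_1$ in turn, and evaluate at $x$. We get
\[
\sum_{J\subseteq\{1,\dots,m\}}\pm t_J\,\partial(w(xs_J))=0\qquad\text{for some }t_J\in T.
\]
All values of $w$ lie in $G'$, where $\partial$ is injective. Hence $w(x)$ is a product of conjugates of the elements $w(xs_J)^{\pm1}$ with $J\ne\varnothing$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{E}\textup{(i)}]
Let $G$ be a metabelian profinite group with $|G_w|<2^{\aleph_0}$. Suppose first that $w$ is a commutator word, and keep the notation of Lemma \ref{cube}.

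Let $\nu$ be the image under $w$ of the Haar measure on $G^k$. It is a Radon probability measure on the compact set $G_w$. If its non-atomic part were non-zero, the support of that part would be a non-empty compact subset of $G_w$ without isolated points. Such a set has at least $2^{\aleph_0}$ points. Hence $\nu$ is purely atomic, and there is a finite set $S\subseteq G_w$ with $\nu(S)>1-2^{-m}$.

Fix $x\in G^k$, and choose $(s_1,\dots,s_m)$ at random according to Haar measure. For each $J\ne\varnothing$, the tuple $xs_J$ is Haar distributed. So with positive probability all $2^m-1$ elements $w(xs_J)$ lie in $S$. By Lemma \ref{cube}, $w(x)$ lies in the normal closure of $S$. The elements of $S$ have finitely many conjugates, so $w(G)$ is generated by finitely many $w$-values.

Therefore $w(G)$ is the closure of the abstract verbal subgroup $w(H)$ of some finitely generated abstract subgroup $H$ of $G$. By Stroud's theorem, every word has finite width in a finitely generated abelian-by-nilpotent group \cite[Section 2.3]{Seg}. That is, for some $r$, each element of $w(H)$ is a product of $r$ elements of $H_w\cup H_w^{-1}$. The set of products of $r$ elements of $G_w\cup G_w^{-1}$ is closed, so it contains $w(G)$. It has fewer than $2^{\aleph_0}$ elements, so $w(G)$ is finite.

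Now let $w$ be arbitrary. The word
\[
u=w(x_1y_1,\dots,x_ky_k)\,w(y_1,\dots,y_k)^{-1}\,w(x_1,\dots,x_k)^{-1}
\]
is a commutator word with at most $|G_w|^3<2^{\aleph_0}$ values. So $u(G)$ is finite, and we may factor it out. Then $w\colon G^k\to G$ is a continuous homomorphism. Its image is a closed subgroup with fewer than $2^{\aleph_0}$ elements, and is therefore finite.
\end{proof}

\subsection{Squarefree powers}
We use three known results.
\begin{itemize}
\item Dicman's lemma: a finite conjugation-invariant set of elements of finite order generates a finite subgroup.
\item A soluble group of prime exponent is nilpotent; see \cite[Chapter 7]{Rob}.
\item Every word is strongly concise in nilpotent profinite groups \cite[Theorem 1.2]{DKS}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{E}\textup{(ii)}]
If $n$ is not squarefree, apply Theorem \ref{C} with $v=x$. So let $n$ be squarefree, and let $G$ be a soluble profinite group with fewer than $2^{\aleph_0}$ $n$th powers.

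In a procyclic subgroup the $n$th powers form an open subgroup, which must be finite. Hence $G$ is periodic. By Dicman's lemma, every finite set of $n$th powers lies in a finite normal subgroup of $G$. A periodic abelian profinite group has finite exponent, so the soluble group $G$ does too. Thus only finitely many primes divide the orders of its elements.

Fix a Sylow pro-$p$ subgroup for each of these primes. Every element of $G$ is a product of commuting elements of prime power order, each conjugate into one of the fixed Sylow subgroups. It therefore suffices to show, for each such Sylow subgroup $P$, that the closed subgroup $N$ generated by the $n$th powers of elements of $P$ is finite.

Since $n$ is squarefree, $P/N$ has exponent dividing $p$. It is soluble, and hence nilpotent. So $P/\overline{[N,P]}$ is nilpotent, and $N/\overline{[N,P]}$ is finite by \cite[Theorem 1.2]{DKS}. Choose finitely many $n$th powers of elements of $P$ that generate $N$ modulo $\overline{[N,P]}$. As $P$ is a pro-$p$ group, they generate $N$ as a closed normal subgroup of $P$. They lie in a finite normal subgroup of $G$, so $N$ is finite.
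\end{proof}

\begin{rem}\label{primes}
By a theorem of Herfort \cite{Her}, the orders of the elements of any periodic profinite group involve only finitely many primes. So the reduction to Sylow subgroups above does not need solubility. For squarefree $n$, the $n$th powers in a pro-$p$ group are its $p$th powers if $p\mid n$, and all its elements otherwise. Hence $x^n$ is strongly concise in all profinite groups if and only if $n$ is squarefree and, for each prime $p\mid n$, the word $x^p$ is strongly concise in pro-$p$ groups. The last condition holds for $p=2,3$ by \cite{DKS}, and remains open for $p\ge5$.
\end{rem}

\end{document}
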